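\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\renewcommand{\d}{\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bC}{{\mathbf C}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\E}{{\mathrm e}}
\newcommand{\iC}{{\mathrm i}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Or}{\operatorname{O}}
\newcommand{\Un}{\operatorname{U}}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\numberwithin{equation}{section}
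\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\begin{document}

\title[Special Lagrangians with prescribed edges]
{Special Lagrangian Submanifolds\\ with Prescribed Edges and Fixed Loci}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $A$ be a real-analytic isotropic $k$-dimensional submanifold,
compact or not, of a Calabi--Yau manifold of complex dimension $k+n$.
Suppose that each symplectic normal space of $A$ contains a copy of a
fixed special Lagrangian cone $\bC\subset\bbC^n$ with smooth link,
varying real-analytically along $A$.

It is proved that $A$ lies in a special Lagrangian submanifold with
exactly these transverse tangent cones. This submanifold is nonsingular
if $\bC$ is a plane, and otherwise its singular set is $A$. No symmetry
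and no spectral condition is needed.

The construction respects any compact symmetry group that fixes $A$
pointwise, and an invariant nonsingular extension is unique precisely
when the group is transitive on the normal spheres. In particular, a
connected real-analytic Lagrangian $A\subset\bbC^k$ has $n$ nonsingular
$\SO(n)$-invariant extensions in $\bbC^{k+n}$ if its Maslov class is
divisible by $n$, and none otherwise. The case $k=1$ of this last
statement is Bryant's theorem.

The proof rests on a new existence theorem for singular nonlinear
\textsc{pde}, obtained from a Carleman estimate and Newton's method.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{sec: intro}

\subsection{Special Lagrangian geometry}\label{ssec: slag}
In this article $M$ is a Calabi--Yau manifold of complex dimension $m$,
not necessarily compact or complete. Thus $M$ has a K\"ahler form
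$\omega$ and a holomorphic $m$-form $\Omega$ that, on each tangent
space, are equivalent to the forms $\omega_0=\sum\d x_j\wedge\d y_j$ and
$\d z=\d z_1\wedge\cdots\wedge\d z_m$ on $\bbC^m$. The metric is
Ricci-flat, and so is real-analytic in holomorphic coordinates.

An $m$-dimensional submanifold is \emph{special Lagrangian} \cite{HL}
when $\omega$ and $\Im\Omega$ restrict to zero on it. It is then locally
calibrated, hence stationary for volume. A stationary $C^1$ submanifold
of a real-analytic Riemannian manifold is real-analytic \cite{Morrey}, so
every $C^1$ special Lagrangian submanifold is real-analytic.

A \emph{regular special Lagrangian cone} is a set
$\bC=\{r\theta\mid r\ge0,\ \theta\in\Sigma\}\subset\bbC^n$, where the
\emph{link} $\Sigma\subset S^{2n-1}$ is a closed embedded submanifold,
possibly disconnected, and $\bC'=\bC\setminus\{0\}$ is special
Lagrangian. The plane $\bbR^n$ is allowed.

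\subsection{The extension problem}\label{ssec: problem}
Submanifolds of special Lagrangians are isotropic. Given a real-analytic
isotropic $A\subset M$ of dimension $k=m-n$, one can ask for a special
Lagrangian that contains $A$ and has assigned behavior transverse to it.

\subsubsection{Codimension one}
For $n=1$, Harvey and Lawson \cite{HL} obtained a locally unique
extension from the Cartan--K\"ahler theorem. For larger $n$ one can try
to thicken $A$ one dimension at a time. This requires a global choice of
normal directions, which may not exist and which is incompatible with
rotational symmetry about $A$. Nor does it produce conical singularities.

\subsubsection{Fixed loci}
Answering a question that arose in Joyce's work on $\Un(1)$-invariant
$3$-folds \cite{JoyceU1}, Bryant \cite{Bryant} treated the action of
$\SO(n)$ on $\bbC\oplus\bbC^n$. He proved that a connected embedded
real-analytic curve in the fixed line has exactly $n$ germs of
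nonsingular invariant extensions, unless it is closed and $n>2$, when it
has none. The symmetry reduces the problem to a singular equation in two
variables, to which a theorem of G\'erard and Tahara \cite{GT} applies.
The same reduction works with any link in place of $S^{n-1}$ (compare
\cite{CU}), so Bryant's solutions also give special Lagrangians in
$\bbC^{n+1}$ that are singular along plane arcs.

\subsubsection{Edges}
Isolated conical singularities have a well-developed perturbation
theory; see \cite{CHS} for minimal submanifolds and \cite{JoyceCS,DG} for
special Lagrangians. Less is known about \emph{edges}, where the model is
$\bbR^k\times\bC$. Rosario-Ortega \cite{RO} studied deformations of a
given special Lagrangian with an edge, and He \cite{He} constructed
branched examples. Collins and Li \cite{CL} proved uniqueness of certain
cylindrical tangent cones. Ye constructed isolated singularities with
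such tangent cones \cite{Ye1}. He also showed \cite{Ye2} that, when $\bC$
is nonplanar and stable with connected link, an exact special Lagrangian
close to $\bbR^k\times\bC$ is singular along a $k$-dimensional
$C^{1,\alpha}$ submanifold. These results do not say which submanifolds
occur as edges.

The closest existence theorem without symmetry is that of Mazzeo and
Parker \cite{MP}. They perturb the product of a circle and a minimal cone
satisfying a strong spectral condition, and obtain minimal submanifolds
whose singular set is a real-analytic curve. This curve is determined
implicitly by boundary data. They conjecture that all small, sufficiently
analytic perturbations of the circle occur, and note that their theorem
does not exclude that the curve never moves. The constructions of
prescribed singular sets by Simon \cite{Simon} and Liu \cite{Liu} require
the freedom to choose the ambient metric.

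\subsection{Results}\label{ssec: results}
The main result, Theorem~\ref{thm: exist}, is that the extension problem
has no obstruction beyond first order. For every real-analytic isotropic
$A$ in every Calabi--Yau manifold, and every regular special Lagrangian
cone $\bC$, each real-analytic field of copies of $\bC$ normal to $A$ is
the field of transverse tangent cones of a special Lagrangian containing
$A$. Compared with Bryant's existence theorem, the symmetry hypothesis is
removed, the ambient space may be curved, $A$ may have any dimension, and
the transverse plane may be replaced by any regular cone.

For instance, every embedded real-analytic curve in $M$, closed or not,
is the singular set of a special Lagrangian with any assigned nonplanar
regular transverse cone (Corollary~\ref{cor: singular}). In the
nonsingular case one obtains a necessary and sufficient topological
condition for $A$ to lie in a special Lagrangian
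(Corollary~\ref{cor: smooth}).

When symmetry is present, the extension can be chosen invariant.
Theorem~\ref{thm: unique} finds all the leading terms by which two
nonsingular extensions can differ, and so determines which groups fixing
$A$ force uniqueness. Theorem~\ref{thm: son} combines these results to
extend Bryant's count to fixed loci of every dimension.

The analytic input is Theorem~\ref{thm: pde}, which takes the place of
the theorem of G\'erard and Tahara. It concerns equations that are
elliptic on the cone and real-analytic along the edge. The idea is to let
the width of the domain of holomorphy along the edge decrease with the
distance $r$ from the edge, as a strictly concave function of $\log r$.
The Fourier weight that measures this width is then a Carleman weight,
and no information on the spectrum of the link is needed.

\subsection{Attributions}\label{ssec: attrib}
The symplectic models in \S\ref{ssec: models} are real-analytic,
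equivariant forms of neighborhood theorems of Weinstein \cite{Weinstein}
and Joyce \cite{JoyceCS}. The uniqueness argument extends Bryant's
inspection of Taylor series, and the Maslov obstruction extends his
argument with rotation numbers. Solving an equation by a commutator
estimate for its adjoint, and convexifying a logarithmic weight, are
techniques of H\"ormander \cite{Hor63,Hor83}. Shrinking domains of
holomorphy are standard in Cauchy--Kowalewski theory \cite{Nirenberg} and
in Newton iteration \cite{Moser}. Mazzeo and Parker \cite{MP} also use
exponential Fourier weights along an edge, together with a Nash--Moser
scheme, to prove that their singular curves are real-analytic.

\section{Special Lagrangians along an isotropic submanifold}
\label{sec: setup}

From now on $A\subset M$ is a connected, embedded, real-analytic
isotropic submanifold of dimension $k$, and $n=m-k\ge2$. Its
\emph{symplectic normal bundle} $\nu=(TA\oplus\iC\,TA)^\perp$ is a
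Hermitian bundle of rank $n$.

\subsection{Cone fields}\label{ssec: fields}
An \emph{adapted frame} at $a\in A$ is a unitary map
$q:\bbC^k\oplus\bbC^n\to T_aM$ with $q(\bbR^k)=T_aA$ and
$q^*\Omega=\pm\d z$. Let $\bC\subset\bbC^n$ be a regular special
Lagrangian cone. A \emph{cone field of type $\bC$} is a subset
$\cC\subset\nu$ whose fibers, near each point of $A$, are
$\cC_a=q_a(\bC)$ for some real-analytic field of adapted frames. When
$\bC=\bbR^n$ it is called a \emph{plane field} and is denoted by $E$.
A plane field is the same thing as a real-analytic subbundle
$E\subset\nu$ for which the planes $T_aA\oplus E_a$ are special
Lagrangian.

\subsubsection{Extensions}\label{sssec: ext}
Let $r$ be the fiber norm on $\nu$. An \emph{extension} of $(A,\cC)$ of
rate $\gamma>0$ is the image $L$ of a topological embedding
$\iota:\cU\to M$ of an open neighborhood of $A$ in $\cC$ with the
following properties. The map $\iota$ is the identity on $A$, it is a
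$C^1$ special Lagrangian embedding on $\cU\setminus A$, and
\begin{equation}\label{eq: rate}
\iota-\exp=O(r^{1+\gamma}),\qquad \d\iota-\d\exp=O(r^\gamma)
\end{equation}
in local coordinates, locally uniformly along $A$. The tangent cone of
$L$ at $a\in A$ is then $T_aA\oplus\cC_a$, with multiplicity one.

If $\bC$ is not a plane, the singular set of $L$ is therefore exactly
$A$. If $\bC$ is a plane, \eqref{eq: rate} shows that $\iota$ is a $C^1$
embedding of all of $\cU$, so $L$ is nonsingular and real-analytic. Thus,
as germs along $A$, the extensions of $(A,E)$ are just the nonsingular
embedded special Lagrangians $L\supset A$ with $TL|_A=TA\oplus E$.

\subsubsection{The group action}\label{sssec: group}
Let $G$ be a compact Lie group, possibly trivial, that acts
real-analytically on $M$ and preserves $\omega$, $\Omega$, $A$ and $\cC$.
It will always be assumed that
\begin{equation}\label{eq: G}
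\text{$A$ is compact, or $G$ fixes every point of $A$.}
\end{equation}
The adapted frames with $q(\bC)=\cC_a$ form a real-analytic principal
bundle $Q\to A$ with compact structure group
\[
H=\Or(k)\times\{h\in\Un(n)\mid \det h=\pm1,\ h\bC=\bC\},
\]
and $\cC=Q\times_H\bC$. The group $K=G\times H$ acts on $Q$, and it acts
on $\bbC^n$ through $H$.

The action on $Q$ has finitely many orbit types. This is standard when
$Q$ is compact. If $G$ fixes $A$ pointwise, each stabilizer is the graph
of a homomorphism $G\to H$. A compact Lie group is not isomorphic to a
proper closed subgroup of itself, so the slice theorem makes the orbit
type locally constant on the connected space $Q/K=A$.

Projecting the Levi-Civita connection form orthogonally to the Lie
algebra of $H$ gives a $G$-invariant real-analytic connection $\alpha$ on
$Q$. Let $\vartheta=(\vartheta_1,\dots,\vartheta_k)$ be the soldering
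form, and let $X_1,\dots,X_k$ be the dual horizontal vector fields.

\subsection{Symplectic models}\label{ssec: models}

\begin{lemma}\label{lem: moser}
Let $\varpi_0,\varpi_1$ be closed real-analytic $2$-forms near the zero
section of a real-analytic vector bundle. Suppose that they are equal and
nondegenerate at the points of the zero section. Then
$f^*\varpi_1=\varpi_0$ for a germ $f$ of a real-analytic diffeomorphism
that agrees with the identity to first order along the zero section.
Moreover, $f$ commutes with every bundle automorphism that multiplies
both forms by the same constant.
\end{lemma}

\begin{proof}
Integration along rays in the fibers gives a real-analytic primitive
$\beta$ of $\varpi_1-\varpi_0$ that vanishes to second order along the
zero section. Let $f$ be the time-one flow of the vector field $V_t$ whose
contraction with $(1-t)\varpi_0+t\varpi_1$ is $-\beta$. This field
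vanishes to second order along the zero section and is preserved by the
automorphisms in question.
\end{proof}

\subsubsection{A neighborhood of the cone}
Write points of $T\bC'$ as $(x,y)$, with $y\in T_x\bC'\subset\bbC^n$. The
pullback of $\omega_0$ by $(x,y)\mapsto x+\iC y$ equals
$-\d(y\cdot\d x)$ at the points of the zero section. By
Lemma~\ref{lem: moser} and the compactness of $\Sigma$, there are $c>0$
and a real-analytic embedding $\Phi:\{|y|<c|x|\}\to\bbC^n$, commuting
with $H$ and with dilations, such that
\begin{equation}\label{eq: Phi}
\Phi^*\omega_0=-\d(y\cdot\d x),\qquad
\Phi(x,y)=x+\iC y+O(|y|^2/|x|).
\end{equation}
The primitive $\lambda_0=\frac12\omega_0(z,\d z)$ of $\omega_0$ (here
$\d z$ is the differential of the position vector) vanishes on $\bC'$.
Hence $\Phi^*\lambda_0=\d S-y\cdot\d x$ for a unique function $S$
vanishing on the zero section. By uniqueness, $S$ is $H$-invariant.

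\subsubsection{A neighborhood of $A$}
Identify $Q\times_H(\bbR^k\times\bbC^n)$ with the normal bundle of $A$ in
$M$ by $[q,p,z]\mapsto q(\iC p,z)$. The $1$-form
\[
\lambda=-p\cdot\vartheta+\tfrac12\,\omega_0(z,\d z+\alpha z)
\]
descends to this bundle, and $\d\lambda=\exp^*\omega$ at the points of
the zero section. Lemma~\ref{lem: moser} gives a $G$-equivariant
real-analytic embedding $\Psi$ of a neighborhood of the zero section into
$M$ that satisfies $\Psi^*\omega=\d\lambda$ and agrees with $\exp$ to
first order along $A$.

\subsubsection{Potentials}\label{sssec: potentials}
For a function $u$ on an open subset of $Q\times\bC'$, let $\nabla u$ be
its gradient along $\bC'$ and put, where it makes sense,
\begin{equation}\label{eq: iota}
\iota_u(q,x)=\Psi[q,p,z],\qquad
p=(X_1u,\dots,X_ku),\quad z=\Phi(x,\nabla u).
\end{equation}
If $u$ is $H$-invariant, $\iota_u$ descends to an embedding of an open
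subset of $\cC\setminus A$. This embedding is Lagrangian. Indeed, by the
$H$-equivariance of $\Phi$ and the $H$-invariance of $S$ and $u$, the
form $\lambda$ pulls back to
\[
-\textstyle\sum_i(X_iu)\,\vartheta_i-\nabla u\cdot(\d x+\alpha x)+\d S
=\d(S-u).
\]

\subsection{Reduction to an equation}\label{ssec: equation}
Let $Y_1,Y_2,\dots$ be the tangential projections to $\Sigma$ of the
coordinate vector fields of the ambient Euclidean space. They span
$T\Sigma$, and $\Delta_\Sigma=\sum Y_a^2$. For a function
$v(q,\theta,r)$, let $\cJ'v$ be the list consisting of $v$ and its
derivatives of orders one and two with respect to $r\p_r$ and the $Y_a$.
Let $\cJ''v$ be the list
\[
rX_iv,\qquad rX_i(r\p_rv),\qquad rX_iY_av,\qquad r^2X_iX_jv,
\]
and put $\cJ v=(\cJ'v,\cJ''v)$. The corresponding independent variables
are $Z=(Z',Z'')$. An equation
\begin{equation}\label{eq: adm}
Pv=F(q,\theta,r,\cJ v),\qquad P=(r\p_r+b)^2+\Delta_\Sigma+c,
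\end{equation}
will be called \emph{admissible} if
\begin{enumerate}
\item $b\ge1$ and $c$ are real constants;
\item $F$ is real-valued and real-analytic near the set $\{r=0,\ Z=0\}$;
\item $F$ and $\p F/\p Z'$ vanish on that set;
\item the right side of \eqref{eq: adm} is $K$-invariant whenever $v$ is.
\end{enumerate}
The operators that will occur are
\begin{equation}\label{eq: Pd}
P_d=\bigl(r\p_r+d+\tfrac{n-2}2\bigr)^2+\Delta_\Sigma
-\bigl(\tfrac{n-2}2\bigr)^2,\qquad d\ge2,
\end{equation}
which satisfy $\Delta_{\bC}(r^dv)=r^{d-2}P_dv$.

\begin{proposition}\label{prop: equation}
There is an admissible equation with $P=P_2$ such that, for $H$-invariant
$v$ and where $r$ and $\cJ v$ are small, $\iota_{r^2v}$ is special
Lagrangian if and only if $v$ satisfies the equation.
\end{proposition}

\begin{proof}
For any $u=r^2v$, invariant or not, and any basis $e_1,\dots,e_n$ of
$T_x\bC'$, let
\[
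\Theta=\frac{\iota_u^*(\Im\Omega)(X_1,\dots,X_k,e_1,\dots,e_n)}
{\iota_u^*(\Re\Omega)(X_1,\dots,X_k,e_1,\dots,e_n)}.
\]
This ratio is independent of the basis and is $K$-invariant when $v$ is.
For $H$-invariant $v$, the special Lagrangian condition is $\Theta=0$.

With $x=r\theta$, homogeneity of $\Phi$ gives
\begin{equation}\label{eq: pz}
p_i=r\,(rX_iv),\qquad
z=r\,\Phi\Bigl(\theta,\ (2v+r\p_rv)\,\theta+\sum_a(Y_av)\,Y_a\Bigr).
\end{equation}
A vector $e\in T_x\bC'$ acts as
$r^{-1}\bigl((e\cdot\theta)\,r\p_r+\sum_a(e\cdot Y_a)Y_a\bigr)$. Thus
$p/r$, $z/r$, and the derivatives of $p$ and $z$ along $X_i$ and $e$ are
real-analytic functions of $(\theta,\cJ v)$, the last being linear in
$e$. Consequently $\Theta=\widehat\Theta(q,\theta,r,\cJ v)$, with
$\widehat\Theta$ real-analytic wherever the denominator is nonzero.

At $r=0$, $Z''=0$, the value of $\iota_u^*\Omega$ on the given vectors
reduces to $\pm\det_\bbC(e_1z,\dots,e_nz)$. If also $Z'=0$, this is real
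and nonzero. Hence $\widehat\Theta$ is real-analytic near
$\{r=0,\ Z=0\}$ and vanishes there. By \eqref{eq: Phi}, to first order in
$\cJ'v$,
\[
e_jz=e_j+\iC\,\nabla_{e_j}\nabla u+\iC\,\mathrm{II}(e_j,\nabla u),
\]
where $\mathrm{II}$ is the second fundamental form of $\bC'$. The last
term is tangent to $\bC'$, so it does not affect the argument of the
determinant to first order. Therefore the linear form
$\Theta_1(q,\theta,Z')=\p_{Z'}\widehat\Theta(q,\theta,0,0)\,Z'$ satisfies
$\Theta_1(q,\theta,\cJ'v)=\Delta_\bC u=P_2v$. Take
$F=\Theta_1-\widehat\Theta$.
\end{proof}

\section{Local uniqueness}\label{sec: unique}

\subsection{Comparing nonsingular extensions}\label{ssec: compare}
Let $L$ be a $G$-invariant extension of a plane field $E$. Applying
Lemma~\ref{lem: moser} to the map $y\mapsto\exp(\iC y)$ on $TL\simeq T^*L$
identifies a neighborhood of $L$ in $M$, symplectically and
equivariantly, with a neighborhood of the zero section in $T^*L$. By
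McLean's computation of the linearization \cite{McLean}, the graph of a
$C^1$-small form $\d u$ is special Lagrangian exactly when
\begin{equation}\label{eq: overL}
\Delta_Lu+R(\d u,\nabla\d u)=0.
\end{equation}
Here $R$, which also depends on the point of $L$, is real-analytic and
vanishes to second order at $(\d u,\nabla\d u)=0$.

Use the normal exponential map of $A$ in $L$ to identify $L$ with $E$
near $A$, and lift functions to $Q\times\bbR^n$. If $\Delta_x$ is the
Laplacian of $\bbR^n$, then
\begin{equation}\label{eq: DeltaL}
\Delta_L=\Delta_x+\textstyle\sum_iX_i^2+\Delta',
\end{equation}
where $\Delta'$ is a real-analytic operator of order two in the $X_i$ and
$\p/\p x_j$ whose second order coefficients vanish at $x=0$.

\subsection{The leading term}
Let $\cH_d$ be the space of $G$-invariant real-analytic functions on $E$
that restrict on each fiber to homogeneous harmonic polynomials of
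degree $d$.

\begin{proposition}\label{prop: leading}
Near $A$, any $G$-invariant extension $L'$ of $(A,E)$ is the graph of
$\d u$ for a unique real-analytic $u=O(r^3)$. Either $u$ vanishes near
$A$, or $u=h+O(r^{d+1})$ for some $d\ge3$ and some nonzero $h\in\cH_d$.
\end{proposition}

\begin{proof}
Since $L'$ is tangent to $L$ along $A$, it is, near $A$, the graph of a
closed invariant real-analytic $1$-form that vanishes to second order on
$A$. Radial integration gives $u$, which is invariant. If the germ of $u$
is not zero, let $h$, of degree $d\ge3$, be the first term of its Taylor
series in $x$ that is not identically zero on $E$. By
\eqref{eq: DeltaL}, $\Delta_Lu=\Delta_xh+O(r^{d-1})$, while
$R=O(r^{2d-4})$ and $2d-4\ge d-1$. The part of \eqref{eq: overL} of
degree $d-2$ is therefore $\Delta_xh=0$.
\end{proof}

\section{Local existence}\label{sec: exist}

\subsection{An existence theorem for singular equations}
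The definition of an admissible equation makes sense in the following
generality.

\begin{theorem}\label{thm: pde}
Let $Q$ be a real-analytic manifold with real-analytic vector fields
$X_1,\dots,X_k$, and let $\Sigma$ be a compact real-analytic
$(n{-}1)$-dimensional submanifold, without boundary, of a Euclidean
space. Let a compact Lie group $K$ act real-analytically on $Q$ with
finitely many orbit types, and orthogonally on the Euclidean space,
preserving $\Sigma$. Let $0<\gamma<1$.

Then every admissible equation has a real $K$-invariant solution $v$ of
class $C^3$ on a set $\{0<r<r_0(q)\}$, with $r_0$ positive, continuous
and invariant, such that $\cJ v=O(r^\gamma)$ locally uniformly on
$Q\times\Sigma$.
\end{theorem}

\begin{remark}[Comparison with G\'erard and Tahara]
In the theorem used in \cite{Bryant}, the linearization at $r=0$ may
contain no derivatives other than $r\p_r$, and its finitely many indicial
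roots must avoid the positive integers. Here $P$ contains
$\Delta_\Sigma$, and its infinitely many indicial roots are unrestricted.
A formal power series solution need not exist, and none is used.
\end{remark}

The proof occupies \S\S\ref{ssec: normal}--\ref{ssec: newton}. Fix
$\delta$ with $0<\delta<\min(\gamma,1-\gamma)$, and write
$\la\xi\ra=(1+|\xi|^2)^{1/2}$. Constants $C$ may depend on the equation
and on $\gamma$ and $\delta$, but not on the parameters $\eps$, $\sigma$,
$\eta$ introduced below.

Two classical results will be used. First, a smooth $K$-manifold with
finitely many orbit types has a closed equivariant smooth embedding in an
orthogonal representation \cite{Mostow,Wasserman}. Second, on a
real-analytic manifold, real-analytic functions extend from closed
real-analytic submanifolds, and real-analytic sections of a real-analytic
vector bundle are dense in the fine $C^0$ and $C^1$ topologies. These are
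standard consequences of \cite{Cartan,Grauert}.

\subsection{Normalization}\label{ssec: normal}

\subsubsection{Reduction to $Q=\bbR^N$}
Approximate a closed equivariant embedding $Q\to\bbR^N$ by a
real-analytic map and average over $K$. This makes $Q$ a closed invariant
real-analytic submanifold of $\bbR^N$. For functions $v$ of
$(t,\theta,r)$, $t\in\bbR^N$, the entries of $\cJ''v$ along $Q$ are linear
combinations of the corresponding entries formed with the $\p/\p t_j$,
with coefficients real-analytic in $(q,r)$. Rewrite $F$ in terms of the
latter, and extend it real-analytically to a neighborhood of
$\bbR^N\times\Sigma\times\{0\}$. Subtracting
$F(t,\theta,0,0)+\p_{Z'}F(t,\theta,0,0)Z'$ restores condition~(3) and
changes nothing over $Q$.

The group $K$ transforms the fields $\p/\p t_j$, and also the fields
$Y_a$, by constant orthogonal matrices. Hence the average of the
$K$-conjugates of the operator $v\mapsto F(t,\theta,r,\cJ v)$ is an
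operator of the same form, satisfying (2) and (3), that commutes with
$K$. By (4), averaging does not change its values over $Q$ on invariant
functions. Since $P$ does not differentiate in $t$, an invariant solution
of the new equation restricts to a solution of the old one.

It may thus be assumed that $Q=\bbR^N$, that $X_j=\p/\p t_j$, and that
the equation commutes with $K$. Fix $\ell=2(N+n)+10$.

\subsubsection{A uniform domain of holomorphy}
For each $j\ge1$ there are $\epsilon_j>0$ and $C_j$ such that $F$ extends
holomorphically in $(t,r,Z)$ to the set where $t$ is within $\epsilon_j$
of the real ball of radius $j+2$ and $|r|+|Z|\le\epsilon_j$, and such
that $F$ and its $\theta$-derivatives of order at most $\ell$ are bounded
there by $C_j$. For $R_1\ge100$ and $R_{j+1}\ge2R_j$, put
\[
\kappa(t)=\sum_{j\ge1}\frac{t}{(R_j^2+t\cdot t)^{1/2}}\,.
\]
This is an $\Or(N)$-equivariant real-analytic diffeomorphism of $\bbR^N$.

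Let $|\Im t|\le3$ and $t_0=\Re t$. The quotient
$(R_j^2+t\cdot t)/(R_j^2+|t_0|^2)$ is within $1/30$ of $1$. So $\kappa$
is holomorphic on this tube, with bounded first and second derivatives,
and its $j$th term has derivative $O\bigl(1/(R_j+|t_0|)\bigr)$. Moreover,
\[
|\det\d\kappa|=\Bigl|\sum_j(R_j^2+t\cdot t)^{-1/2}\Bigr|^{N-1}\,
\Bigl|\sum_jR_j^2\,(R_j^2+t\cdot t)^{-3/2}\Bigr|,
\]
and all the summands have argument less than $\pi/4$ in absolute value.
Keeping only the first terms shows that $(\d\kappa)^{-1}$ and its first
derivatives grow at most polynomially in $|t_0|$.

If $R_j\le|t_0|<R_{j+1}$, or if $j=1$ and $|t_0|<R_1$, then
\[
|\kappa(t_0)|\le j+2,\qquad |\kappa(t)-\kappa(t_0)|\le C_0(j+1)/R_j,
\]
with $C_0\ge1$ independent of the sequence. Choose
$R_j\ge\max\bigl(C_j,\,C_0(j+1)/\epsilon_j\bigr)$ and pull the equation
back by $\kappa$. It keeps its form, and now, for some $p$, the function
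$F$ is holomorphic on
\begin{equation}\label{eq: tube}
|\Im t|\le3,\qquad |r|+|Z|\le C^{-1}\la t_0\ra^{-p},
\end{equation}
where it and its $\theta$-derivatives of order at most $\ell$ are bounded
by $C\la t_0\ra^p$.

\subsubsection{Rescaling}
For small $\eps>0$, set
\begin{equation}\label{eq: subst}
g=\eps\,\E^{-t\cdot t},\qquad r=g^2\E^s,\qquad v=g\,w(s,\theta,t).
\end{equation}
Then $r\p_r=\p_s$ and
$r\p_{t_j}v=g^3\E^s(\p_{t_j}+4t_j\p_s-2t_j)w$. Let $D^\alpha$ denote a
word of length $|\alpha|$ in the operators
\[
\p_s,\qquad Y_a,\qquad \E^{\delta s}\p_{t_j},
\]
and let $W=(D^\alpha w)_{|\alpha|\le2}$. Then $\cJ'v=gW'$, where $W'$ is
part of $W$, and $\cJ''v=g^3\E^{(1-\delta)s}\,\Gamma W$, where the
entries of the matrix $\Gamma$ are polynomials in $t$, $g$ and
nonnegative real powers of $\E^s$. The equation becomes
\begin{equation}\label{eq: weq}
Pw=\widetilde F(W):=
g^{-1}F\bigl(t,\theta,g^2\E^s,gW',g^3\E^{(1-\delta)s}\,\Gamma W\bigr)
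=\sum_\mu F_\mu(s,\theta,t)\,W^\mu,
\end{equation}
and it still commutes with $K$.

On the tube, $|g|\le\E^9\eps\,\E^{-|t_0|^2}$. So, for small $\eps$, the
arguments of $F$ lie in \eqref{eq: tube} whenever $W$ is in the closed
complex unit polydisc and $\Re s\le1$. By condition~(3), $F$ and its
$\theta$-derivatives are bounded by $|r|+|Z''|+|Z'|^2$ times a polynomial
in $|t_0|$. Cauchy's estimates now bound $F_\mu$ and its
$(s,\theta)$-derivatives of order at most $\ell$, for $s\le0$ and
$|\Im t|\le3$, by $C\eps\,\E^{\gamma_\mu s}\E^{-|t_0|^2/2}$. Here $C$ is
independent of $\mu$, and
\[
\gamma_\mu=1\ \ (\mu=0),\qquad \gamma_\mu=1-\delta\ \ (|\mu|=1),\qquad
\gamma_\mu=0\ \ (|\mu|\ge2).
\]
Shifting the contour in the Fourier transform with respect to $t$ gives
\begin{equation}\label{eq: Fhat}
|\p_{s,\theta}^\alpha\widehat F_\mu(s,\theta,\xi)|
\le C\eps\,\E^{\gamma_\mu s}\E^{-3|\xi|},\qquad |\alpha|\le\ell,\ s\le0.
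\end{equation}

\subsection{Function spaces}\label{ssec: spaces}
Let $\Lambda$ be the Fourier multiplier $\la\xi\ra$ in the variable $t$.
For $1\le\sigma\le2$ put $\rho=\sigma-\E^{\delta s}$, so that
$0<\rho<2$ when $s<0$. On $\cZ=(-\infty,-1)\times\Sigma\times\bbR^N$
define
\[
\|w\|_{\sigma,\beta,j}^2=\sum_{|\alpha|\le j}
\bigl\|\E^{-\beta s}\E^{\rho\Lambda}\p^\alpha w\bigr\|_{L^2(\cZ)}^2,
\]
where $\p^\alpha$ runs over words in $\p_s$, $Y_a$ and $\p_{t_j}$.
Abbreviate
\[
\|w\|_{\sigma,\beta}=\|w\|_{\sigma,\beta,\ell},\qquad
\tn w_\sigma^2=\sum_{|\alpha|\le2}\|D^\alpha w\|_{\sigma,\gamma}^2.
\]
These norms increase with $\sigma$ and $\beta$ and are invariant under
$K$ and under complex conjugation. Conjugation by
$\E^{-\beta s}\E^{\rho\Lambda}$ turns $\p_s$ into
$\p_s+\beta+\delta\E^{\delta s}\Lambda$. Hence $\|w\|_{\sigma,\beta,j}$
is equivalent, uniformly in $\sigma$, to the $H^j(\cZ)$ norm of
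$\E^{-\beta s}\E^{\rho\Lambda}w$.

There is a product estimate
\begin{equation}\label{eq: product}
\|aw\|_{\sigma,\beta+\beta',j}\le
C\,\|a\|_{\sigma,\beta}\,\|w\|_{\sigma,\beta',j},\qquad 0\le j\le\ell.
\end{equation}
To see it, note that $\la\xi+\zeta\ra\le\la\xi\ra+|\zeta|$ and Young's
inequality give, for fixed $(s,\theta)$,
\[
\|\E^{\rho\Lambda}(aw)\|_{L^2(\bbR^N)}\le
C\,\|\E^{\rho\Lambda}a\|_{H^N(\bbR^N)}\,
\|\E^{\rho\Lambda}w\|_{L^2(\bbR^N)},
\]
and likewise with $a$ and $w$ exchanged. Taking the supremum of the $H^N$
factor over $(s,\theta)$ costs at most $n$ more derivatives. In each term
$\p^\alpha a\,\p^{\alpha'}w$ of Leibniz's formula, either
$|\alpha|\le\ell-N-n$ or $|\alpha'|\le j-N-n$. This proves
\eqref{eq: product}.

Since $\gamma+\delta<1$ and $\delta<1-\delta$, the bound \eqref{eq: Fhat}
and Young's inequality give
\begin{equation}\label{eq: Fnorms}
\begin{gathered}
\|F_0\|_{2,\gamma+\delta}\le C\eps,\qquad
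\|F_\mu\|_{2,\delta}\le C\eps\quad(|\mu|=1),\\
\|F_\mu w\|_{\sigma,\beta}\le C\eps\,\|w\|_{\sigma,\beta}
\quad(\text{all }\mu).
\end{gathered}
\end{equation}

\subsection{A Carleman estimate}\label{ssec: carleman}
Consider an operator
\begin{equation}\label{eq: L}
\cL=P-\sum_{|\alpha|\le2}a_\alpha D^\alpha,\qquad
\|a_\alpha\|_{\sigma,\delta}\le\eta\le1,\qquad
a_\alpha=0\ \text{ for }s\ge-\tfrac32.
\end{equation}
Let $T=T_\sigma=\E^{-\gamma s}\E^{\rho\Lambda}$, and indicate conjugation
by $T$ with a subscript. Then
\[
\cL_T=T\cL T^{-1}=P_T-\sum a_\alpha^\sharp D_T^\alpha,\qquad
P_T=(\p_s+\tau)^2+\Delta_\Sigma+c,
\]
where
\[
\tau=b+\gamma+\delta\E^{\delta s}\Lambda,\qquad
a^\sharp=\E^{\rho\Lambda}\,a\,\E^{-\rho\Lambda}.
\]
For $s<0$ one has $1\le\tau\le C\Lambda$. In this subsection, norms,
inner products and adjoints are those of
$L^2\bigl((-\infty,0)\times\Sigma\times\bbR^N\bigr)$. A \emph{test
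function} is a function on this set whose Fourier transform in $t$ is
smooth and has compact support.

\begin{proposition}\label{prop: carleman}
There is $\eta_0>0$, independent of $\sigma$, such that, if
$\eta\le\eta_0$, then
$\|\E^{\delta s/2}\phi\|\le C\,\|\cL_T^*\phi\|$ for all test functions
$\phi$.
\end{proposition}

\begin{proof}
Call $\p_s$, $Y_a$, $\E^{\delta s}\p_{t_j}$ and $\E^{\delta s}\Lambda$
the \emph{basic} operators, and write $\cD^\alpha$ for words in them. The
commutator of two basic operators is a combination of basic operators
with coefficients in $C^\infty(\Sigma)$. The adjoint of a basic operator
is plus or minus itself, plus a function in $C^\infty(\Sigma)$. Put
\[
\psi=\E^{\delta s/2}\tau^{-1/2},\qquad
\cN^2=\sum_{|\alpha|\le2}\|\psi\,\tau^{2-|\alpha|}\cD^\alpha\phi\|^2.
\]
Since $\psi\tau^2\ge\E^{\delta s/2}$, it suffices to prove that
$\cN\le C\|\cL_T^*\phi\|$.

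\smallskip\noindent\emph{Step 1: the operator $P_T$.}
Take the Fourier transform in $t$, and let a prime denote $\p_s$. The
symmetric and skew parts of $P_T$ are
$P_+=\p_s^2+\tau^2+\Delta_\Sigma+c$ and $P_-=2\tau\p_s+\tau'$.
Integration by parts gives
\[
\|P_T^*\phi\|^2-\|P_T\phi\|^2=-4\Re(P_+\phi,P_-\phi)
=\int 8\tau'|\phi'|^2+(8\tau^2\tau'-2\tau''')|\phi|^2.
\]
Here $\tau'''=\delta^2\tau'$ and
$\tau'=\delta^2\E^{\delta s}\Lambda\ge C^{-1}\E^{\delta s}\tau$.
Therefore
\begin{equation}\label{eq: positive}
\|\psi\tau^2\phi\|^2\le C\,\bigl([P_T,P_T^*]\phi,\phi\bigr).
\end{equation}

Next let $n_j=\|\psi\tau^{2-j}\nabla^j\phi\|$, where $\nabla$ is the
covariant derivative of $\bbR\times\Sigma$. The $s$-derivatives of $\psi$
and $\tau$ are $O(\psi)$ and $O(\tau)$, uniformly in $\xi$. The $L^2$
estimate for $\p_s^2+\Delta_\Sigma$, applied to $\psi\phi$, gives
$n_2\le C(\|\psi P_T^*\phi\|+n_1+n_0)$. Integration by parts gives
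$n_1^2\le Cn_0(n_1+n_2)$. The other basic operators are multipliers
bounded by $C\tau$. Hence
\begin{equation}\label{eq: elliptic}
\cN\le C\bigl(\|\psi P_T^*\phi\|+\|\psi\tau^2\phi\|\bigr).
\end{equation}

\smallskip\noindent\emph{Step 2: the coefficients.}
For $j=0,1$, say that a family $B(s,\theta)$ of operators on
$L^2(\bbR^N)$ has \emph{class $j$} if its kernel on the Fourier side
satisfies
\[
|B(s,\theta;\xi+\zeta,\xi)|\le
\eta\,\E^{\delta s}\,\tau(s,\xi)^{-j}\,k_{s,\theta}(\zeta),\qquad
\int\la\zeta\ra^2k_{s,\theta}(\zeta)\,\d\zeta\le C.
\]
Class $0$ is preserved by products, by adjoints, and by multiplication by
smooth functions on $\Sigma$. The ratio of $\tau(s,\xi+\zeta)$ to
$\tau(s,\xi)$ and its reciprocal are at most $C\la\zeta\ra$. So Young's
inequality gives, for $B$ of class $j$,
\begin{equation}\label{eq: young}
\|\tau^{i}B\,\tau^{j-i}\|_{L^2(\bbR^N)\to L^2(\bbR^N)}
\le C\eta\,\E^{\delta s},\qquad -2\le i\le2.
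\end{equation}

Let $a$ be any of the coefficients $a_\alpha$. Up to a constant factor,
the kernel of $a^\sharp$ is
\begin{equation}\label{eq: kernel}
\E^{\rho(\la\xi+\zeta\ra-\la\xi\ra)}\,\widehat a(s,\theta,\zeta).
\end{equation}
By Sobolev's inequality and the choice of $\ell$,
\begin{equation}\label{eq: moments}
\int\la\zeta\ra^6\E^{\rho|\zeta|}\,
|\p_{s,\theta}^\beta\widehat a(s,\theta,\zeta)|\,\d\zeta
\le C\eta\,\E^{\delta s},\qquad|\beta|\le4.
\end{equation}
Commutation with a basic operator either differentiates
\eqref{eq: kernel} in $(s,\theta)$, or multiplies it by
$\iC\,\E^{\delta s}\zeta_j$ or
$\E^{\delta s}(\la\xi+\zeta\ra-\la\xi\ra)$. Thus $a^\sharp$ and its
iterated commutators with at most four basic operators have class $0$.

If $a_1$ and $a_2$ are two coefficients, then
$[a_1^\sharp,(a_2^\sharp)^*]$ has class $1$. Indeed,
$(a_2^\sharp)^*=\E^{-\rho\Lambda}\,\overline{a_2}\,\E^{\rho\Lambda}$.
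The frequencies $\zeta$ of $a_1$ and $\zeta'$ of $\overline{a_2}$
contribute
$\widehat{a_1}(\zeta)\,\widehat{\overline{a_2}}(\zeta')\,
(\E^{\rho x_1}-\E^{\rho x_2})$
to the kernel of the commutator at $(\xi+\zeta+\zeta',\xi)$, where
\[
\begin{aligned}
x_1&=\la\xi+\zeta+\zeta'\ra-2\la\xi+\zeta'\ra+\la\xi\ra,\\
x_2&=-\la\xi+\zeta+\zeta'\ra+2\la\xi+\zeta\ra-\la\xi\ra.
\end{aligned}
\]
Both numbers are at most $|\zeta|+|\zeta'|$. Their difference is twice a
mixed second difference of the function $\la\xi\ra$, whose Hessian is
$O(\la\xi\ra^{-1})$. Hence
\[
|\E^{\rho x_1}-\E^{\rho x_2}|\le
C\,\E^{\rho(|\zeta|+|\zeta'|)}\la\zeta\ra^2\la\zeta'\ra^2\la\xi\ra^{-1}.
\]
The assertion follows from \eqref{eq: moments} and
$\tau\le C\la\xi\ra$.

\smallskip\noindent\emph{Step 3: the perturbation.}
The operator $P_T$ is a combination of words $\cD^\alpha$,
$|\alpha|\le2$, with constant coefficients, and so is each $D_T^\alpha$.
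Therefore $[\cL_T,\cL_T^*]-[P_T,P_T^*]$ is a combination of commutators
$[U\cD^\beta,(\cD^\alpha)^*V^*]$ with $|\alpha|,|\beta|\le2$, where each
of $U$ and $V$ is $1$ or some $a^\sharp$, and not both are $1$.

After reordering factors, such a commutator equals
$(\cD^\alpha)^*[U,V^*]\cD^\beta$ plus terms containing at most three
basic operators. Every commutator produced in the reordering uses up one
basic operator, so no coefficient is commuted more than four times. By
Step~2, the whole expression is thus a finite sum of terms
$(\cD^\alpha)^*B\,\cD^\beta$ in which $|\alpha|,|\beta|\le2$, the
operator $B$ has class $j\in\{0,1\}$, and $|\alpha|+|\beta|\le3+j$. Apply
\eqref{eq: young} with $i=|\alpha|-\frac32$. Since
$i-j\le\frac32-|\beta|$ and $\tau\ge1$,
\[
|(B\cD^\beta\phi,\cD^\alpha\phi)|\le C\eta\,
\|\E^{\delta s/2}\tau^{\frac32-|\beta|}\cD^\beta\phi\|\,
\|\E^{\delta s/2}\tau^{\frac32-|\alpha|}\cD^\alpha\phi\|
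\le C\eta\,\cN^2.
\]
Because $([\cL_T,\cL_T^*]\phi,\phi)\le\|\cL_T^*\phi\|^2$, it follows from
\eqref{eq: positive} that
\[
\|\psi\tau^2\phi\|^2\le C\,\|\cL_T^*\phi\|^2+C\eta\,\cN^2.
\]
Also, $(\cL_T-P_T)^*$ is a sum of terms $B\cD^\alpha$ with $B$ of class
$0$ and $|\alpha|\le2$. By \eqref{eq: young} and $\psi\le1$,
\[
\|\psi P_T^*\phi\|\le\|\cL_T^*\phi\|+C\eta\,\cN.
\]
Inserting the last two inequalities in \eqref{eq: elliptic} gives
$\cN^2\le C\|\cL_T^*\phi\|^2+C\eta\,\cN^2$. For small $\eta$ the final
term can be absorbed.
\end{proof}

\subsection{The linear equation}\label{ssec: linear}

\begin{proposition}\label{prop: linear}
After decreasing $\eta_0$, the following holds. Let
$1\le\sigma'<\sigma\le2$, let $\cL$ satisfy \eqref{eq: L} with
$\eta\le\eta_0$, and let $f$ vanish for $s\ge-\frac32$ and have
$\|f\|_{\sigma,\gamma+\delta}<\infty$. Then $\cL w=f$ has a solution on
$\cZ$ with
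\begin{equation}\label{eq: linest}
\tn w_{\sigma'}\le
C\,(\sigma-\sigma')^{-2\ell-4}\,\|f\|_{\sigma,\gamma+\delta}.
\end{equation}
If $\cL$ and $f$ are real and $K$-invariant, then $w$ can be chosen real
and $K$-invariant.
\end{proposition}

\begin{proof}
Extend $f$ by zero. By Proposition~\ref{prop: carleman}, the functional
$\cL_T^*\phi\mapsto(\phi,Tf)$ is well defined and has norm at most
$C\|\E^{-\delta s/2}Tf\|\le C\|f\|_{\sigma,\gamma+\delta}$. It is
represented by some $y\in L^2$ obeying the same bound. Then $\cL_Ty=Tf$
weakly on $s<0$, and $w=T^{-1}y$ is a weak solution of $\cL w=f$.

Derivatives will be gained one at a time. Take equally spaced numbers
$\sigma=\sigma_0>\dots>\sigma_{\ell+2}=\sigma'$, with spacing $\varsigma$.
Fix cutoff functions $\chi_0(s),\dots,\chi_{\ell+2}(s)$ that equal $1$
for $s\le-1$ and $0$ for $s\ge-\frac12$, with $\chi_j=1$ near the support
of $\chi_{j+1}$. Put $y_j=\chi_jT_{\sigma_j}w\in L^2$, and let $B_j$ be
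the operator $\sum a_\alpha^\sharp D_T^\alpha$ formed with $\sigma_j$.

Let $\Delta$ and $H^i$ be the Laplacian and the Sobolev spaces of
$\bbR\times\Sigma\times\bbR^N$. Then $B_j:H^{i+2}\to H^i$ has norm at
most $C\eta$ for $-2\le i\le\ell$. For $i\ge0$ this follows from
\eqref{eq: product}. For $i<0$ it follows by duality, since
\eqref{eq: kernel} and \eqref{eq: moments} bound $(a^\sharp)^*$ on $H^1$
and $H^2$. So, for small $\eta_0$, the map
$\Delta-1-B_j:H^{i+2}\to H^i$ is invertible for all these $i$, with
uniformly bounded inverse.

The cutoffs equal $1$ near the supports of $f$ and the $a_\alpha$, so
\[
(\Delta-1-B_{j+1})\,y_{j+1}=T_{\sigma_{j+1}}f+
\bigl((\Delta-1)\chi_{j+1}-\chi_{j+1}P_T\bigr)\,
\E^{-\varsigma\Lambda}y_j.
\]
The operator in parentheses on the right has order at most one in
$(s,\theta)$ and at most two in $t$. Its composition with
$\E^{-\varsigma\Lambda}$ therefore maps $H^j$ to $H^{j-1}$ with norm at
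most $C\varsigma^{-2}$. As the operator on the left is injective on
$L^2$, induction on $j$ gives $y_{j+1}\in H^{j+1}$ and
\[
\|y_{j+1}\|_{H^{j+1}}\le C\,\|f\|_{\sigma,\gamma+\delta}
+C\varsigma^{-2}\|y_j\|_{H^j},\qquad0\le j\le\ell+1.
\]
Since $\tn w_{\sigma'}\le C\|y_{\ell+2}\|_{H^{\ell+2}}$, this proves
\eqref{eq: linest}. For the last assertion, average $\Re w$ over $K$.
\end{proof}

\subsection{Newton's method}\label{ssec: newton}

\begin{proof}[Proof of Theorem~\ref{thm: pde}]
Let $\chi(s)$ be smooth, equal to $1$ for $s\le-2$ and to $0$ for
$s\ge-\frac32$. The equation to be solved on $\cZ$ is
$Pw=\chi\widetilde F(W)$. Its linearization at $w$ is an operator $\cL_w$
of the form \eqref{eq: L}, with
$a_\alpha=\chi\,\p\widetilde F/\p W_\alpha(W)$. For an increment
$\dot w$, with list of derivatives $\dot W$, put
\[
\mathcal R(w,\dot w)=\chi\bigl(\widetilde F(W+\dot W)-\widetilde F(W)
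-\p_W\widetilde F(W)\,\dot W\bigr).
\]
Sum the power series \eqref{eq: weq} using \eqref{eq: product},
\eqref{eq: Fnorms} and $\delta\le\gamma$. This gives $c_0>0$ such that,
whenever $\tn w_\sigma$ and $\tn{\dot w}_\sigma$ are at most $c_0$,
\begin{equation}\label{eq: nonlin}
\|a_\alpha\|_{\sigma,\delta}\le C\eps,\qquad
\|\mathcal R(w,\dot w)\|_{\sigma,\gamma+\delta}
\le C\,\tn{\dot w}_\sigma^2.
\end{equation}
Take $\eps$ so small that the first bound is at most $\eta_0$.

Now let $\sigma_j=1+2^{-j}$ and $w_0=0$. Suppose that $w_j$ is real and
invariant with $\tn{w_j}_{\sigma_j}\le c_0$, and that
$f_j=\chi\widetilde F(W_j)-Pw_j$ vanishes for $s\ge-\frac32$ and has
finite norm $e_j=\|f_j\|_{\sigma_j,\gamma+\delta}$. This holds for $j=0$,
with $e_0\le C\eps$. Solve $\cL_{w_j}\dot w_j=f_j$ by
Proposition~\ref{prop: linear}, and set $w_{j+1}=w_j+\dot w_j$. Then
$f_{j+1}=\mathcal R(w_j,\dot w_j)$, which again vanishes for
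$s\ge-\frac32$. By \eqref{eq: linest} and \eqref{eq: nonlin}, there is
$C_1\ge1$, independent of $j$ and $\eps$, with
\[
\tn{\dot w_j}_{\sigma_{j+1}}\le C_1^{j+1}e_j,\qquad
e_{j+1}\le C_1^{j+1}e_j^2,
\]
the second inequality holding as long as
$\tn{\dot w_j}_{\sigma_{j+1}}\le c_0$.

The numbers $x_j=C_1^{j+2}e_j$ thus satisfy
$\tn{\dot w_j}_{\sigma_{j+1}}\le x_j$ and $x_{j+1}\le x_j^2$. Choose
$\eps$ so that $2x_0\le\min(1,c_0)$. Then $\sum x_j\le c_0$, so the
induction continues indefinitely. The $w_j$ converge in $\tn\cdot_1$ to a
real invariant $w$, which solves \eqref{eq: weq} for $s<-2$. By Sobolev's
inequality, $w$ is $C^3$ and $W=O(\E^{\gamma s})$. Undoing
\eqref{eq: subst} and $\kappa$, and restricting to $Q$, gives the
required $v$.
\end{proof}

\subsection{Application}\label{ssec: apply}
Besides the equation of Proposition~\ref{prop: equation},
Theorem~\ref{thm: pde} applies to \eqref{eq: overL}, where it yields a
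converse to Proposition~\ref{prop: leading}.

\begin{proposition}\label{prop: realize}
In the setting of \S\ref{sec: unique}, let $d\ge3$ and $h\in\cH_d$. Then
\eqref{eq: overL} has a $G$-invariant real-analytic solution
$u=h+O(r^{d+1})$ near $A$.
\end{proposition}

\begin{proof}
Put $u=h+r^dv$, with $\Sigma=S^{n-1}$. Each first derivative of $u$ with
respect to the $X_i$ and $\p/\p x_j$ is $r^{d-1}$ times a real-analytic
function of $(q,\theta,r,\cJ v)$. Each second derivative is $r^{d-2}$
times such a function. As $d\ge3$, it follows that $r^{2-d}R$,
$r^{2-d}\Delta'u$ and $r^{2-d}\sum X_i^2h$ are real-analytic functions of
$(q,\theta,r,\cJ v)$ that vanish at $r=0$. Since $\Delta_xh=0$,
multiplying \eqref{eq: overL} by $r^{2-d}$ gives
\[
P_dv=-\textstyle\sum_ir^2X_i^2v+r\,F_1(q,\theta,r,\cJ v)
\]
with $F_1$ real-analytic. This equation is admissible.

Let $v$ be a solution given by Theorem~\ref{thm: pde}. Then $u$ descends
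to a $G$-invariant function on $L$ near $A$, and extends across $A$ as a
$C^2$ function with $u-h=O(r^{d+\gamma})$. The graph of $\d u$ is a $C^1$
special Lagrangian, so $u$ is real-analytic. Hence $u-h=O(r^{d+1})$.
\end{proof}

\section{Conclusions}\label{sec: conclusions}

The geometric theorems can now be assembled. The first one describes how
far a nonsingular extension is from being unique.

\begin{theorem}\label{thm: unique}
Let $E$ be a plane field along $A$, let $G$ be as in
\S\ref{sssec: group}, and let $L$ be a $G$-invariant extension of
$(A,E)$. The leading terms of the potentials of the other $G$-invariant
extensions are exactly the nonzero elements of the spaces $\cH_d$,
$d\ge3$.

Suppose that $G$ fixes $A$ pointwise, and let $a\in A$. If $G$ is
transitive on the unit sphere of $E_a$, then every $G$-invariant
extension of $(A,E)$ coincides with $L$ near $A$. Otherwise $\cH_d\ne0$
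for infinitely many $d$, and there are uncountably many distinct germs of
$G$-invariant extensions.
\end{theorem}

\begin{proof}
The first statement combines Propositions~\ref{prop: leading}
and~\ref{prop: realize}.

Let $G$ fix $A$ pointwise. Averaging over $G$ is then a real-analytic
projection of the bundle of harmonic polynomials of degree $d$ on the
fibers of $E$. Its image is a real-analytic vector bundle whose
real-analytic sections form $\cH_d$. Thus $\cH_d\ne0$ if and only if the
unit sphere of $E_a$ carries a nonzero invariant spherical harmonic of
degree $d$. If the action is transitive, this happens only for $d=0$.
Otherwise the connected sphere carries a nonconstant continuous invariant
function. Its powers are linearly independent, so the invariant part of
$L^2(S^{n-1})$ has infinite dimension, and infinitely many degrees occur.
\end{proof}

Next comes the main theorem.

\begin{theorem}\label{thm: exist}
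Let $M$ be a Calabi--Yau manifold of complex dimension $k+n$, $n\ge2$,
and let $A\subset M$ be a connected, embedded, real-analytic isotropic
submanifold of dimension $k$. Let $\bC\subset\bbC^n$ be any regular
special Lagrangian cone, and let $\cC$ be any cone field of type $\bC$
along $A$.

Then, for each $\gamma\in(0,1)$, the pair $(A,\cC)$ has a special
Lagrangian extension $L$ of rate $\gamma$. If $\bC$ is a plane, $L$ is a
nonsingular embedded real-analytic submanifold. Otherwise the singular
set of $L$ is exactly $A$. In both cases the tangent cone of $L$ at each
$a\in A$ is $T_aA\oplus\cC_a$.

If a compact Lie group $G$ acts real-analytically on $M$, preserves
$\omega$, $\Omega$, $A$ and $\cC$, and satisfies \eqref{eq: G}, then $L$
can be chosen $G$-invariant.
\end{theorem}

\begin{proof}
The trivial group satisfies \eqref{eq: G}, so it is enough to construct
an invariant extension. The link $\Sigma$ is real-analytic by
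\S\ref{ssec: slag}, and $K=G\times H$ has finitely many orbit types on
$Q$ by \S\ref{sssec: group}. Theorem~\ref{thm: pde} therefore gives a
$K$-invariant solution $v$ of the equation of
Proposition~\ref{prop: equation}, with $\cJ v=O(r^\gamma)$.

Put $u=r^2v$. By \eqref{eq: pz}, the quantities $p$ and $z-x$ in
\eqref{eq: iota} are $O(r^{1+\gamma})$, and their derivatives along the
$X_i$ and along unit vectors of $\bC'$ are $O(r^\gamma)$. Hence, for a
small $G$-invariant neighborhood $\cU$ of $A$ in $\cC$, the map $\iota_u$
is defined on $\cU\setminus A$ and is a $G$-equivariant special
Lagrangian embedding there. Extend it by the identity on $A$. The result
is a topological embedding, since $x$ depends continuously on
$\Phi(x,y)$ and has comparable length. It satisfies \eqref{eq: rate}
because $\Psi$ agrees with $\exp$ to first order along $A$. The remaining
assertions follow from \S\ref{sssec: ext}.
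\end{proof}

\begin{corollary}\label{cor: smooth}
The submanifold $A$ lies in a nonsingular embedded special Lagrangian
submanifold of $M$ if and only if there is a continuous field of special
Lagrangian $m$-planes along $A$ that contains $TA$.
\end{corollary}

\begin{proof}
Tangent planes give necessity. Conversely, such a field is $TA\oplus E$
for a continuous subbundle $E\subset\nu$. Regard $E$ as a field of
orthogonal projections. The allowed projections form a real-analytic
bundle of compact submanifolds of $\operatorname{End}_\bbR(\nu)$.
Approximate $E$ by a real-analytic section of
$\operatorname{End}_\bbR(\nu)$, and take the nearest allowed projection
in each fiber. This gives a plane field, to which
Theorem~\ref{thm: exist} applies.
\end{proof}

\begin{corollary}\label{cor: singular}
Suppose that $A$ is contractible, or is orientable of dimension at most
three. Then, for every nonplanar regular special Lagrangian cone
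$\bC\subset\bbC^n$, there is a special Lagrangian in $M$ whose singular
set is $A$ and whose tangent cone at each point of $A$ is congruent to
$\bbR^k\times\bC$.
\end{corollary}

\begin{proof}
Contracting $\Omega$ with the oriented unit $k$-vector of $A$ makes $\nu$
an $\SU(n)$-bundle. It is trivial in both cases, since $\SU(n)$ is
$2$-connected. Approximation as in the previous proof gives a
real-analytic trivialization, which carries $\bC$ to a cone field.
\end{proof}

\begin{example}[Curves of $T^2$-cones]
Every curve is isotropic. So each connected embedded real-analytic curve
in a Calabi--Yau $4$-fold is the singular set of a special Lagrangian
whose transverse cone is the Harvey--Lawson cone
\[
\{\,z\in\bbC^3\mid |z_1|=|z_2|=|z_3|,\ z_1z_2z_3\in[0,\infty)\,\}.
\]
\end{example}

The final result returns to Bryant's setting, with a fixed locus of any
dimension. For a Lagrangian $A\subset\bbC^k$, let $\det^2:A\to S^1$ send
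$a$ to the square of the complex determinant of an orthonormal basis of
$T_aA$. Its homotopy class is the \emph{Maslov class}
$\mu_A\in H^1(A,\bbZ)$.

\begin{theorem}\label{thm: son}
Let $\SO(n)$, $n\ge2$, act on $\bbC^k\oplus\bbC^n$ through the second
summand. A nonsingular embedded invariant special Lagrangian meets
$\bbC^k$ in a real-analytic Lagrangian submanifold of $\bbC^k$, possibly
empty.

Conversely, let $A\subset\bbC^k$ be a connected, embedded, real-analytic
Lagrangian. The number of germs along $A$ of nonsingular embedded
invariant special Lagrangians with fixed locus $A$ is $n$ if
$\mu_A\in nH^1(A,\bbZ)$, and is zero otherwise.
\end{theorem}

\begin{proof}
Let $L$ be such a special Lagrangian and let $a\in L\cap\bbC^k$. The
invariant plane $T_aL$ is the sum of its intersections with $\bbC^k$ and
$\bbC^n$. Both are isotropic, so both are Lagrangian in their summands.
The fixed set of a compact group acting real-analytically on $L$ is a
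real-analytic submanifold whose tangent space is the fixed part of
$T_aL$. This proves the first statement. It also shows that any invariant
extension of a Lagrangian $A\subset\bbC^k$ has fixed locus exactly $A$
after being shrunk.

Let $z=x+\iC y$ be a nonzero vector in an invariant Lagrangian plane of
$\bbC^n$. Then $\omega_0(z,\xi z)=0$ for all $\xi\in\mathfrak{so}(n)$,
that is, $x\wedge y=0$. The orbit of $z$ therefore spans a plane
$\E^{\iC\varphi}\bbR^n$. So the invariant Lagrangian planes are the
planes $\E^{\iC\varphi}\bbR^n$, parametrized by $\E^{2\iC\varphi}\in S^1$.
The sum $T_aA\oplus\E^{\iC\varphi}\bbR^n$ is special Lagrangian exactly
when
\[
{\det}^2(a)\,\bigl(\E^{2\iC\varphi}\bigr)^n=1.
\]
Invariant plane fields thus correspond to continuous $n$th roots of
$1/\det^2$, and these roots are automatically real-analytic. There are
$n$ of them if $n$ divides $\mu_A$, and none otherwise. Each plane field
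has an invariant extension by Theorem~\ref{thm: exist}, and its germ is
unique by Theorem~\ref{thm: unique}.
\end{proof}

\begin{remark}[Plane curves]
For $k=1$, an arc has $\mu_A=0$, while an embedded closed curve has
$\mu_A=\pm2$. Theorem~\ref{thm: son} then reduces to the existence,
$n$-uniqueness and nonexistence statements of \cite{Bryant}.
\end{remark}

\begin{remark}[Scope]
The extensions are constructed along all of $A$, but only in a
neighborhood of $A$ whose size is not estimated. In particular,
Theorem~\ref{thm: exist} does not settle the conjecture of \cite{MP},
which concerns a boundary value problem on a tube of fixed radius.
Uniqueness has been considered only for nonsingular extensions.
\end{remark}

\end{document}
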